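# Wild attractors in generic one-parameter families

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bruin, Keller, Nowicki and van Strien constructed wild attractors for interval maps with a very flat critical point, and asked whether such attractors occur in generic one-parameter families. We answer this positively for real analytic maps. There is a non-empty open set of analytic one-parameter families of interval maps, with only quadratic critical points, such that every family in it contains a map with a wild Cantor attractor. In particular, polynomials of high degree with a wild attractor form a set of Hausdorff codimension at most one. The proof combines a random walk with explicit drift and a steering mechanism based on saddle-node cascades. It is not computer-assisted.

## 1. Introduction

### 1.1. Wild attractors

Let $f$ be an interval map and $\mathcal C$ a compact invariant set with basin $B(\mathcal C)=\{x:\omega(x)\subset\mathcal C\}$. We call $\mathcal C$ a *wild Cantor attractor* if it is a minimal Cantor set and $B(\mathcal C)$ is meagre but has positive Lebesgue measure. Such a set is a metric attractor in the sense of Milnor [Mi], but not a topological one.

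**Theorem (Bruin–Keller–Nowicki–van Strien [BKNS]).** *A Fibonacci unimodal map of sufficiently high critical order has a wild Cantor attractor.*

Smooth unimodal maps with a quadratic critical point have no wild attractor [Ly, GSS]. Dudko and Gaidashev [DG] studied the Fibonacci renormalization cycle by computer-assisted methods. They found no wild attractor for critical order $3.8$, and found one for order $5.1$.

### 1.2. How many parameters are needed?

As noted in [BKNS], a flat critical point can be replaced by a chain of $N$ quadratic ones, each mapped onto the next. The chain acts as one critical point of order $2^N$. Together with the Fibonacci combinatorics this imposes $N$ conditions, and the orders found in [DG] call for $N\ge3$. One therefore does not expect to meet these examples by varying a single parameter.

The preprint version of [BKNS] asks whether wild attractors nevertheless appear generically in one-parameter families, that is, whether the maps having one form a set of codimension one among all smooth interval maps. We show that one parameter suffices in the analytic category. We do not treat the $C^r$ topology.

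### 1.3. Sources of the method

We use generalized renormalization in the sense of [LM, Ly]. The chain of folds, and the reduction of wildness to transience of a random walk, come from [BKNS]. Our walk is a different one, and we use no result about Fibonacci maps. Saddle-node cascades are handled by the Douady–Lavaurs theory [Do, Sh].

Sets which meet curves robustly, although their topological dimension seems too small, are familiar from the blenders of Bonatti and Díaz [BD]. The stabilization of an unstable system by a finely quantized input is an idea from control theory [NE].

## 2. Wild attractors in one-parameter families: Statement of the main result

Write $\mathbb D_\rho=\{|x|<\rho\}\subset\mathbb C$. Let $\mathcal F$ be the Banach space of bounded holomorphic functions $f_t(x)$ of $(t,x)\in\mathbb D_2\times\mathbb D_2$ which are real for real arguments.

**Theorem A** *(Robust occurrence of wild attractors).* *There is a non-empty open set $\mathcal U\subset\mathcal F$ such that every family in $\mathcal U$ has the following properties.*

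1. *For all $t\in[-1,1]$, the map $f_t$ sends $[-1,1]$ into itself, and its critical points there are non-degenerate.*
2. *For some $t\in[-1,1]$, the map $f_t$ has a wild Cantor attractor.*

*The set $\mathcal U$ contains a family $P+tQ$ with $P$ and $Q$ real polynomials.*

**Theorem B** *(Codimension of wild polynomials).* *For every sufficiently large $D$, the real polynomials of degree at most $D$ which have a wild Cantor attractor form a subset of $\mathbb R^{D+1}$ of Hausdorff dimension at least $D$.*

Theorem B follows from Theorem A, since the projection of this set along $Q$ has non-empty interior.

The proof uses three kinds of renormalization of a chain of $N$ folds.

* The operator $\mathcal R_0$ acts on maps slightly beyond the Chebyshev parameter. It drives typical orbits towards the critical points. It has $N$ unstable directions, while we have only one parameter.
* A saddle-node renormalization can be performed at distance approximately $\varepsilon$ from the bifurcation, for any small $\varepsilon>0$, with an error of order $\varepsilon^{3/2}$. It consumes no parameter, because the phase of the passage becomes the new parameter. Thus $\varepsilon$ is an almost continuous control.
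* The operator $\mathcal R_i$, $1\le i<N$, makes this control act on the $i$-th link of the chain.

We choose, in this order, a large $N$, a large number $m$ of consecutive applications of $\mathcal R_0$, and a small size $r$ of the control.

## 3. Real renormalization

Put
$$\ell=2^N,\qquad Z=\exp(\log^2\ell),\qquad R=10Z,\qquad \eta=Z^{-1/2}.$$
Unless the variable $r$ is involved, the symbols $O,o,\asymp$ refer to $N\to\infty$, with absolute constants. Thus $\ell=Z^{o(1)}$ and $Z^{1/\ell}=1+o(1)$. Constants depending only on $N$ are denoted $C_N,c_N$. Vectors carry the maximum norm. A holomorphic map is *real* if it takes real points to real points.

### 3.1. States

A *shape* is a tuple $s=(\psi_0,\dots,\psi_N,\log z,\log b)$. Here $\psi_0$ is bounded and holomorphic on $\mathbb D_{Z^2}$, the other $\psi_k$ are bounded and holomorphic on $\mathbb D_R$, and all vanish at $0$. We work in the Banach ball $\|s\|<1$, where
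$$\|s\|=\max\Big\{10\|\psi_0\|_\infty,\ \max_{k\ge1}\frac{\|\psi_k\|_\infty}{\eta},\ 10|\log z-\log Z|,\ \frac{2|\log b-2\log Z|}{\log Z}\Big\}.$$
Set
$$\chi_k(x)=x(1+\psi_k(x)),\qquad \beta(x)=z+b^{-1}x(1+\psi_0(x)).$$
These maps are univalent near $\overline{\mathbb D}_{R/2}$ and $\overline{\mathbb D}_{Z^2/2}$ respectively.

A *state* is a pair $y=(s,a)$ with $a\in\mathbb C^N$. It defines a dynamical system on $N$ copies of $\mathbb C$, indexed modulo $N$:

* the *fold* $q_k(x)=\chi_k^{-1}(x^2+a_k)$ goes from copy $k$ to the disc $\mathbb D_{R/2}$ in copy $k+1$;
* the *lateral branch* $\beta^{-1}:\beta(\mathbb D_{Z^2/2})\to\mathbb D_{Z^2/2}$ acts in copy $1$.

Using principal square roots, put
$$g=q_N\circ\dots\circ q_1,\qquad h_k(x)=\sqrt{\chi_k(x)-a_k},\qquad G=h_1\circ\dots\circ h_N.$$
Then $G$ is an inverse branch of $g$.

### 3.2. Renormalization of a state

For each $k$ choose an inverse branch $V_k$ of an iterate of the system, defined near $0$ in copy $k+1$ and taking values near the critical value of $q_k$. If $V_k$ is the identity, we call link $k$ *short*. Put $U_k=\chi_k\circ V_k$, and choose scales satisfying
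$$\gamma_{k+1}=\gamma_k^2/U_k'(0),\qquad \gamma_{N+1}=\gamma_1=:\gamma. \tag{3.1}$$
The new folds $\gamma_{k+1}^{-1}V_k^{-1}(q_k(\gamma_kx))$ have the same form as the old ones, with
$$\tilde\chi_k(x)=\frac{U_k(\gamma_{k+1}x)-U_k(0)}{\gamma_k^2},\qquad a_k=U_k(0)+\gamma_k^2\,\tilde a_k. \tag{3.2}$$
As new lateral branch we take a branch of an iterate, rescaled by $\gamma$. For fixed choices of branches, the new state depends holomorphically on the old one.

### 3.3. The operators $\mathcal R_i$

Fix $0\le i<N$, and put $\mu=2^i$, $\nu=\ell/\mu$. The operator $\mathcal R_i$ uses
$$V_N=-G^j\circ\beta,\qquad V_i=-h_{i+1}\circ\dots\circ h_N\circ h_1\circ\dots\circ h_i\quad(\text{if }i\ge1).$$
All other links are short. The integer $j$ and the new lateral branch are specified in the proof below. It is convenient to prescribe the old shape and the new parameters.

**Proposition 3.1.** *There is a real holomorphic map $(s,\tilde a)\mapsto(\tilde s,a)$ on $\{\|s\|<1,\ |\tilde a|<R\}$ such that $\mathcal R_i(s,a)=(\tilde s,\tilde a)$. Moreover,*
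$$\|\tilde s\|=o(1),\qquad a=a^{[i]}+O(\eta),\qquad \gamma=-Z^{-3}(1+o(1)),$$
*and $|\gamma_{k+1}|\le|\gamma_k|/Z$ for $k<N$. Here $a^{[i]}$ is a real vector with $|a^{[i]}|<3$, and $a^{[0]}_N=-1+o(1)$.*

*Proof.* **1) Inverse branches.** Write $C=-a_N$. Write $A=-a_i$ if $i\ge1$, and $A=0$ if $i=0$. The set $E=\{|\log x|<1\}$ is convex and lies in $\operatorname{Re}x>1/3$. Consequently
$$|\log(u+v)|<1+\log2<1.7\qquad(u,v\in E). \tag{3.3}$$
Let $\mathcal A$ be the set of $a$ such that $C\in E$, $A\in E$ if $i\geq1$, and $|a_k|<\eta$ for the short links. It is a unit polydisc in the coordinates $\log C$, $\log A$, $a_k/\eta$.

Let $a\in\mathcal A$. On a definite enlargement of $\mathbb D_{1/4}\cup E\cup\{|\log(x/Z)|<1/5\}$, all the radicands in $G$ lie in the right half-plane, away from zero. Each square root halves the relative error, so
$$G=G_0\,e^{O(\eta)},\qquad G_0(x)=\big((x+C)^{1/\nu}+A\big)^{1/\mu}.$$
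On the set itself, Cauchy estimates give
$$G'=G_0'\,(1+O(\ell\eta)),\qquad |G'|\asymp\frac1{\ell(1+|x|)},\qquad G''/G'=O(1). \tag{3.4}$$
By convexity of $E$ and $Z^{1/\ell}\to1$, the map $G$ sends $E$ and $\beta(\mathbb D_{Z^2})$ into $\{|\log x|<0.86\}$. Hence it has a fixed point $p$ there, which attracts these sets at rate $O(1/\ell)$. In the same way, for $i\ge1$,
$$U_i(0)=-(A^{1/\mu}+C)^{1/\nu}e^{O(\eta)},\qquad |U_i'(0)|\asymp1/\ell, \tag{3.5}$$
and $U_i''/U_i'=O(1)$ on $\mathbb D_{1/4}$.

**2) The parameters.** Consider the model map of $\mathcal A$ which replaces $C$ by the fixed point of $G_0$, replaces $A$ by $(A^{1/\mu}+C)^{1/\nu}$ if $i\ge1$, and replaces the other coordinates by $0$. By (3.3) it sends $\mathcal A$ into $0.9\mathcal A$. It therefore contracts the Kobayashi metric by an absolute factor and has a unique fixed point $a^{[i]}$. This point is real and satisfies $C>1$. For $i\ge1$ it also satisfies $C>A^{1/\mu}>1$.

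Let $\lambda\asymp1/\ell$ and $d\asymp1/\ell$ be the model values of $G'(p)$ and $-U_i'(0)$ at $a^{[i]}$; if $i=0$ put $d=1$ instead. Choose integers $j,j'\asymp\ell\log\ell$ with
$$\lambda^jd^\nu=Z^{-3\ell+O(1)},\qquad \lambda^{j'}d^\nu=Z^{-2\ell+O(1)}.$$
Equations (3.1) amount to
$$\gamma^{\ell-1}=U_N'(0)\,U_i'(0)^\nu.$$
Here and below, factors involving $U_i$ are omitted when $i=0$. Take the holomorphic root which is negative on real states.

By (3.4) and (3.5), $|\gamma|=Z^{-3+o(1)}$ throughout $\mathcal A$, and $|\gamma_{k+1}|\le|\gamma_k|/Z$ for $k<N$. Hence
$$a\mapsto\big(U_k(0)+\gamma_k^2\tilde a_k\big)_k$$
sends $\mathcal A$ into $0.9\mathcal A$ and is $O(\eta)$-close to the model map. Its unique fixed point depends holomorphically on $(s,\tilde a)$ and equals $a^{[i]}+O(\eta)$.

At this fixed point $G'(p)=\lambda(1+O(\ell\eta))$ and $-U_i'(0)=d(1+O(\ell\eta))$. Therefore
$$(\ell-1)\log(-\gamma)=j\log\lambda+\nu\log d+O(\log Z),$$
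which gives the estimate for $\gamma$.

**3) The new folds.** For every $k$ we have $U_k''/U_k'=O(1)$ on $\mathbb D_{1/4}$. So (3.2) gives $\|\tilde\psi_k\|_\infty=O(R|\gamma|)=o(\eta)$.

**4) The new lateral branch.** For $x\in\mathbb D_{1/4}$ define
$$u=\chi_N(-G^{j'}(x))-a_N,\qquad \xi_N=\sqrt u,\qquad \xi_k=\sqrt{U_k(\pm\xi_{k+1})-a_k},$$
with the minus sign exactly when $k=i$. Put $L(x)=\xi_1$. This is an inverse branch of an iterate of $g$.

Since $\gamma_N^2=\gamma U_N'(0)$, (3.2) and (3.4) give $a_N-\chi_N(-p)=Z^{O(1)}\gamma_N^2$. This is smaller than $p-G^{j'}(x)$ by a factor $Z^{-\ell+O(1)}$. Descending induction gives $|\xi_k/\gamma_k|=(Z(1+o(1)))^{2^{k-1}}$. Hence, by (3.2),
$$\xi_k^2=\pm U_k'(0)\,\xi_{k+1}\,(1+O(1/Z)).$$
Multiplying these relations, we obtain
$$L(x)^\ell=(-U_i'(0))^\nu\,\big(p-G^{j'}(x)\big)\,e^{O(\eta)}.$$
Thus $L=Z^{-2}(1+o(1))$. By (3.4), the logarithmic derivative of $p-G^{j'}$ is $1+O(1/\ell)$ times that of $p-G$. Cauchy estimates now give
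$$\log(-L'/L)=-\log\ell+O(1)\quad\text{on }\mathbb D_{1/5}.$$

Put $\tilde\beta(x)=-L(\gamma x)/\gamma$; the minus sign is allowed because $q_1$ is even. Then
$$\tilde z=Z(1+o(1)),\qquad \log\tilde b=2\log Z+O(\log\ell),\qquad \|\tilde\psi_0\|_\infty=O(1/Z).$$
Hence $\|\tilde s\|=o(1)$. $\square$

For $\|s\|\le1/2$ and $|\tilde a|\le4$, Cauchy estimates show that infinitesimal variations satisfy
$$\|\delta\tilde s\|+|\delta a|+|\delta\log\gamma|\le o(1)\,\big(\|\delta s\|+|\delta\tilde a|/Z\big). \tag{3.6}$$

### 3.4. Passage through a saddle-node

Write $w=(a_1,\dots,a_{N-1})$. The map $x^\ell+c_0$ has a saddle-node at $p_0=\ell^{-1/(\ell-1)}$ when $c_0=p_0-p_0^\ell$. Suppose $|w|<\eta$ and $|a_N-c_0|<1/\ell$. On discs $|x-p_0|=O(1/\ell)$ we then have $g(x)=x^\ell+a_N+O(\eta)$.

Let $x_*$ be the point near $p_0$ at which $g'=1$, and put
$$\varepsilon=g(x_*)-x_*=a_N-c_0+O(\eta). \tag{3.7}$$
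We use $(s,w,\varepsilon)$ as coordinates.

For $\varepsilon=0$, in the coordinate $x=p_0(1+u/\ell)$, the map $g$ tends to $e^u-1$ as $N\to\infty$. The critical value $v=\chi_N^{-1}(a_N)$ tends to $u=-1$. So for real states with $\varepsilon=0$, the forward orbit of $v$ and the $G$-orbit of $z$ converge to a non-degenerate parabolic point.

For small $\varepsilon\neq0$ we renormalize with $V_N=G^j\circ\beta$, where $j$ is the length of the passage. All other links are short, and we keep the old lateral branch.

**Proposition 3.2.** *Let $y^\infty$ be a real state with $w=0$, $\varepsilon=0$ and $\|s\|\le1/4$. There are a neighbourhood $\mathcal N$ of $y^\infty$ and a real holomorphic map on $\mathcal N\times\mathbb D_3$,*
$$\mathcal P(y,\tau)=\big(\tilde s;\ \gamma^{-2}a_1,\dots,\gamma^{-2^{N-1}}a_{N-1},\ \tau\big),$$
*where $\tilde s$ and $\gamma$ are holomorphic, $\|\tilde s\|\le1/3$, $|\gamma|<1$ and $\gamma=1+o(1)$, with the following property.*

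*Fix $K$ and let $r\to0$. Let $\varepsilon_*\in[r/2,2r]$. Let $y(\varepsilon)$ be a real holomorphic curve in $\mathcal N$, parametrized by its $\varepsilon$-coordinate on $|\varepsilon-\varepsilon_*|<r^{5/4}$, with $\|y'\|\le K$. Then there are $j$ and a real holomorphic function $\varepsilon(\tau)=\varepsilon_*+O(r^{3/2})$ on $\mathbb D_2$ such that the renormalization of $y(\varepsilon(\tau))$ equals*
$$\mathcal P(y(\varepsilon_*),\tau)+o(r),$$
*uniformly in the curve and in $\tau$.*

*Proof.* We use the following facts on parabolic implosion [Do, Sh]. They hold for small $\varepsilon$ in a sector around the positive axis, locally uniformly in the other parameters.

* There are Fatou coordinates $\Phi^-$ near $v$ and $\Phi^+$ near $z$. They depend holomorphically on $y$ and converge as $\varepsilon\to0$.
* They satisfy $\Phi^-\circ G^j=\Phi^+-j+T(y)$. Here $T=\alpha(y)\varepsilon^{-1/2}+O(|\log\varepsilon|)$ is holomorphic, and $\alpha$ is holomorphic and non-zero near $y^\infty$.
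* An orbit $x_0,\dots,x_j$ passing from near $v$ to near $z$ satisfies $|x_l-x_*|\le C_N/(1+\min(l,j-l))$.

**1) An almost invariant vector field.** Put $P=g-\mathrm{id}$ and $\rho=|x-x_*|+|\varepsilon|^{1/2}$, so that $P=O(\rho^2)$ near $x_*$. In this step and the next, constants may depend on $N$. For a holomorphic function $\varphi$ put
$$X=Pe^\varphi,\qquad e_\varphi=\log\frac{X\circ g}{g'X}.$$
We have $e_0=P\kappa$ with $\kappa$ holomorphic.

Suppose $e_\varphi=P\kappa$ with $\kappa=O(\rho^n)$. Replacing $\varphi$ by $\varphi-\int_{x_*}^x\kappa$ replaces $\kappa$ by
$$-P\int_0^1(1-t)\,\kappa'(x+tP)\,dt=O(\rho^{n+1}).$$
After finitely many such changes, $e_\varphi=O(\rho^{10})$.

**2) The derivative of the passage.** We claim that for $|\varepsilon|\asymp r$,
$$\log(g^j)'(x_0)=\Theta^-(x_0,y)+\Theta^+(x_j,y)+o(r), \tag{3.8}$$
where $\Theta^\pm$ are holomorphic and affine in $\varepsilon$.

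A fixed number of initial and final iterates contribute holomorphic terms, which we expand to first order in $\varepsilon$. On the rest of the orbit, the sum of $\log g'$ telescopes to boundary values of $\log X$ minus $\sum e_\varphi(x_l)$.

For fixed $x_0$, the estimate $|g^l(x_0)-x_*|=O(1/l)$ holds on the whole disc $|\varepsilon|<c_Nl^{-3}$. Indeed, in the coordinate $-1/(x-x_*)$ the $n$-th iterate is a fixed translation up to an error $O(1/n+|\varepsilon|n^2)$. Thus $e_\varphi(g^l(x_0))=O(l^{-10})$ on this disc. Its first Taylor coefficient in $\varepsilon$ is $O(l^{-7})$, and the Taylor remainder is $O(l^{-4}|\varepsilon|^2)$.

Use this expansion for $l$ up to a small multiple of $r^{-1/3}$, and argue in the same way backwards from $x_j$. The remaining terms, and the tails of the two series of affine parts, add up to $O(r^3)$. This proves (3.8).

**3) Definition of $\mathcal P$.** Near $z$ replace $G^j$ by the solution of
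$$\xi'(x)=\exp\big(-\Theta^-(\xi(x),y)-\Theta^+(x,y)\big).$$
Put $U_N=\chi_N\circ\xi\circ\beta$, and determine the initial value $\xi(z)$ by
$$U_N(0)=a_N-\gamma^\ell\tau,\qquad \gamma^{\ell-1}=U_N'(0). \tag{3.9}$$

We estimate $\xi'$. In the coordinate $u$, the first inverse iterate takes $z$ to a point of size $\asymp\log Z$, with derivative $\asymp1/Z$. The following inverse iterates are close to $\log(1+u)$. They reach a bounded region with derivative $Z^{o(1)}$. The passage from there to $v$ has derivative $\asymp1$, by convergence to $e^u-1$.

Hence $|\xi'|=Z^{-1+o(1)}$ and $\xi''/\xi'=O(1)$ on $|x-z|<1$. So $U_N'(0)$ has modulus $Z^{-3+o(1)}$, and is positive for real data. It follows that (3.9) is solved by contraction, with $\xi(z)$ close to $v$, and that $|\gamma|<1$ and $\gamma=1+o(1)$.

Define $\mathcal P$ by (3.2), with $\tilde\beta(x)=\beta(\gamma x)/\gamma$. On $\mathbb D_R$ we have $|U_N''/U_N'|\le Z^{-2+o(1)}$, so $\|\tilde\psi_N\|_\infty=o(\eta)$. The other $\psi_k$ are restricted to smaller discs, $\tilde b=b$, and $\tilde z=z/\gamma$. Thus $\|\tilde s\|\le1/3$ if $\mathcal N$ is small.

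**4) The phase.** Along the given curve, $T$ is asymptotically affine on the scale $r^{3/2}$, with slope of order $r^{-3/2}$. Choose $j$ so that $\Phi^+(z)-j+T$ is within $1$ of $\Phi^-(v)$ at $\varepsilon_*$. As $\varepsilon$ varies by $O(r^{3/2})$, the point $G^j(z)$ then covers a fixed neighbourhood of $v$ univalently.

By Rouché's theorem, the equation $\tilde a_N=\tau$ has a unique solution $\varepsilon(\tau)$ there. It is holomorphic and real. Finally, $y(\varepsilon(\tau))=y(\varepsilon_*)+O(r^{3/2})$, and (3.8) gives the asserted approximation. $\square$

## 4. Wild attractors in one-parameter families: The construction

### 4.1. A periodic model orbit

A *block of type* $i\in\{1,\dots,N-1\}$ consists of a saddle-node renormalization, then $m$ applications of $\mathcal R_0$, then one application of $\mathcal R_i$. In a *model block*, the first step is replaced by $\mathcal P$.

Denote the initial state of a model block by $y=(s,w,\varepsilon)$ and its final state by $\tilde y=(\tilde s,\tilde w,\tilde\varepsilon)$. Denote by $(s^\star,a^\star)$ the state to which $\mathcal R_i$ is applied.

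First omit $\mathcal P$. Prescribe the shape at the beginning of the run of $\mathcal R_0$, and small values of $\tilde w,\tilde\varepsilon$ at the end. By (3.6) and (3.7), the equations of Proposition 3.1 for the intermediate states form a contraction with constant $o(1)$. They have a unique solution, and the influence of either boundary condition decreases at least by a factor $2$ at each step.

In particular, for $\tilde w=0$ and $\tilde\varepsilon=0$, the final state converges as $m\to\infty$ to a real state $y_i^\infty$ independent of the initial shape. Apply Proposition 3.2 at these $N-1$ states.

Now let $y$ be near one of them. Require the run to begin with the shape of $\mathcal P(y,\tau)$, where $\tau$ is the value of $a_N$ at the beginning of the run. This shape is $\frac13$-Lipschitz in $\tau\in\mathbb D_2$, so the equations are still a contraction. We obtain $\tilde s,s^\star,a^\star,\tau$ as holomorphic functions of $(y,\tilde w,\tilde\varepsilon)$. They describe a model block starting at $y$ exactly when
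$$w_k=M_ka_k^\star\qquad(1\le k<N). \tag{4.1}$$
Here $M_k$ is the product of the factors $\gamma^{2^k}$ over $\mathcal P$ and the run. For $k\ne i$ we have $a_k^\star=\gamma_k^2\tilde w_k$, with the scale of $\mathcal R_i$.

Summing (3.6) along the run gives the following estimates for large $m$.

* **(a)** $|M_k|\le Z^{-m}$, and the derivatives of $\tilde s$, $a^\star$ and $\log M_k$ are bounded by $C_N$.
* **(b)** The derivatives of $\tilde s$ and $a^\star$ with respect to $y$ are bounded by $C_N2^{-m}$.
* **(c)** If $y$ is fixed, then $\|\delta s^\star\|+|\delta\log M_k|=O(\ell/Z)\,|\delta a^\star|$.

Let the types $i(n)$, $n\in\mathbb Z$, run cyclically through $1,\dots,N-1$, and set $\varepsilon=0$ at the start of every block. By (a) and (b), the matching conditions for consecutive blocks are a contraction for large $m$, in a norm giving sufficient weight to $w$. We obtain a real periodic model orbit $y_n^0$, with $|w_n^0|=O(Z^{-m})$.

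Every component of $w_n^0$ is non-zero. Indeed, by (4.1) the $k$-th component is a non-zero multiple of $a_k^\star$ in the next block of type $k$, and that number is close to $a_k^{[k]}<-1$.

**Lemma 4.1.** *For large $m$, each block of this orbit has the following properties.*

1. *With $y$ and $\tilde w$ fixed, $\big|\partial\log(M_ia_i^\star)/\partial\tilde\varepsilon\big|\ge c_N$.*
2. *With $y$ fixed, the $\varepsilon$-coordinate of $\mathcal R_i\mathcal R_0^m\mathcal P(y,\tau)$ has non-zero derivative in $\tau$.*

*Proof.* 1) The derivative of $\mathcal R_i$ is bounded independently of $m$. Together with (c), this gives $|\delta a^\star|\ge c_N|\delta\tilde\varepsilon|$.

Since $\tilde w$ is fixed and of size $O(Z^{-m})$, the variations of the terms $\gamma_k^2\tilde w_k$ in (3.2) are negligible. So only $A=-a_i^\star$ and $C=-a_N^\star$ vary appreciably. Differentiating (3.5), we get
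$$\delta\log A=\frac{(1+o(1))\,C}{\nu\,(A^{1/\mu}+C)}\,\delta\log C+O(\eta)|\delta a^\star|.$$
The coefficient is at least a constant times $1/\ell$. Hence $|\delta\log A|$ is at least a constant times $|\delta a^\star|/\ell$. By (c), this dominates $|\delta\log M_i|$.

2) Let $\delta\tau\ne0$. Then $\delta a^\star\ne0$, because $y$ and $a^\star$ determine $\tau$. Since $w$ is fixed, (4.1) and (c) give $\delta a_k^\star=O(\ell/Z)|\delta a^\star|$ for $k<N$. Thus $|\delta a^\star|=|\delta a_N^\star|$.

By (3.4), $\partial U_N(0)/\partial a_N=O(1/\ell)$. Differentiating (3.2) therefore gives
$$|\delta\tilde a_N|\ge\frac{|\delta a^\star|}{2\gamma_N^2},\qquad |\delta\tilde a_k|=O\Big(\frac{|\delta a^\star|}{\gamma_k^2}\Big)=O(Z^{-2})\,|\delta\tilde a_N|\quad(k<N).$$
By (3.6), (3.7) and Cauchy estimates, $\delta\tilde\varepsilon=(1+o(1))\,\delta\tilde a_N\ne0$. $\square$

By part 2 we may replace the variable $\tau$ by $\tilde\varepsilon$. The model blocks become real holomorphic maps
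$$y_{n+1}=F_n(y_n,\varepsilon_{n+1}),\qquad F_n(y_n^0,0)=y_{n+1}^0,$$
where $\varepsilon_{n+1}$ is the $\varepsilon$-coordinate of $y_{n+1}$. We regard it as a control.

### 4.2. Steering the linearized system

**Lemma 4.2.** *For large $m$, the linearization of $(F_n)$ along $(y_n^0)$ has the following properties.*

1. *It has a real periodic solution $Y_n$ with $\delta\varepsilon_n=1$ for all $n$.*
2. *There is a constant $C'$ such that every real initial vector $\delta y_0$ admits real controls for which $\|\delta y_n\|\le C'2^{-n}\|\delta y_0\|$ for all $n\ge0$.*

*Proof.* Use the relative variations $\omega_{n,k}=\delta w_{n,k}/w_{n,k}^0$. Then $|\delta w_n|=O(Z^{-m})|\omega_n|$. Differentiate the equation for $\tilde s$, and the logarithm of (4.1). By (a) and (b), up to terms whose coefficients tend to zero as $m\to\infty$, the linearized equations are
$$\delta s_{n+1}=\Lambda(\delta\varepsilon_{n+1}), \tag{4.2}$$
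$$\omega_{n,k}=\omega_{n+1,k}+\Lambda(\delta s_n,\delta\varepsilon_n,\delta\varepsilon_{n+1})\qquad(k\ne i(n)), \tag{4.3}$$
$$\omega_{n,i(n)}=\kappa_n\,\delta\varepsilon_{n+1}+\Lambda(\delta s_n,\delta\varepsilon_n). \tag{4.4}$$
Here each $\Lambda$ stands for a linear map of norm at most $C_N$. By Lemma 4.1, $c_N\le|\kappa_n|\le C_N$.

Suppose the controls are given for all $n\in\mathbb Z$. Then (4.2) determines the shapes. Equation (4.4) determines each component of $\omega$ once in every $N-1$ blocks, and (4.3), read backwards, determines it at the other times. The same holds when bounded inhomogeneous terms are added, with bounds independent of $m$. The neglected terms are therefore absorbed by a Neumann series. Constant controls give a unique bounded solution, which is periodic. This proves part 1.

For part 2, prescribe $\delta s_0,\omega_0,\delta\varepsilon_0$ and set $\delta\varepsilon_n=0$ for $n\ge N$. For $n=0,\dots,N-2$ in turn, the component $\omega_{n,i(n)}$ is known from $\omega_0$ by (4.3), read forwards. Then (4.4) determines $\delta\varepsilon_{n+1}$, and (4.2) determines $\delta s_{n+1}$. All remaining unknowns are determined as in part 1.

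This solves the system uniquely, also with inhomogeneous terms. In the norm $\sup_n2^n\|\cdot\|$ the solution operator is bounded independently of $m$. A Neumann series again absorbs the neglected terms. $\square$

### 4.3. Selection of the parameter

Fix $m$ large enough for the preceding lemmas and for Proposition 5.4 below. The requirement there depends only on $N$.

**Proposition 4.3.** *There is $\rho>0$ such that, for every $K$ and all sufficiently small $r$, the following holds. Let $y(\varepsilon)$, $|\varepsilon-r|<r^{5/4}$, be a real holomorphic curve parametrized by its $\varepsilon$-coordinate, with*
$$\|y'\|\le K,\qquad \|y(r)-y_0^0-rY_0\|\le\rho r.$$
*Then some real state on this curve admits infinitely many blocks of renormalization, of types $i(0),i(1),\dots$, staying $O(r)$-close to the model orbit.*

*Proof.* Increase $K$ so that it exceeds $1+\|\partial F_n/\partial\varepsilon\|$ near the model orbit.

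Suppose we have a curve $y_n(\cdot)$ as in Proposition 3.2, and a selected value $\varepsilon_n\in[r/2,2r]$. Apply that proposition, and then the remaining operators of the block. By Lemma 4.1(2), a piece of the resulting curve can be parametrized by its $\varepsilon$-coordinate on a disc around $0$ independent of $r$. On this disc,
$$y_{n+1}(\varepsilon)=F_n\big(y_n(\varepsilon_n),\varepsilon\big)+o(r).$$
By Cauchy estimates, its derivative is at most $K$ on a smaller fixed disc. We may therefore select any $\varepsilon_{n+1}\in[r/2,2r]$ and continue.

Choose a multiple $n_*$ of $N-1$ with $C'2^{-n_*}\le1/2$, and choose $\rho$ with $C'\rho\le1/2$. Apply Lemma 4.2(2) to the deviation of the selected state from $y_0^0+rY_0$, and select $\varepsilon_n=r+\delta\varepsilon_n$ for $1\le n\le n_*$. These values lie in $[r/2,2r]$.

During these $n_*$ blocks the selected states remain $O(r)$-close to the model orbit, and the linearization is valid up to $o(r)$. The final deviation from $y_{n_*}^0+rY_{n_*}$ is at most $\rho r/2+o(r)\le\rho r$. Hence the procedure can be repeated indefinitely.

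It selects nested non-empty compact real intervals on the original curve. Any point of their intersection has the required property. $\square$

### 4.4. Realization by interval maps

Consider the model block which starts at $y_{-1}^0+rY_{-1}$ with phase $\tau$. Let $y^\star(\tau)$ be its state just before the last operator $\mathcal R_i$. Let $\tau_r$ be the phase for which the final $\varepsilon$-coordinate equals $r$. The final state at $\tau_r$ is $y_0^0+rY_0+O(r^2)$. So a disc of radius $O(r)$ around $\tau_r$ yields a curve satisfying the hypotheses of Proposition 4.3 with room to spare.

Place $N$ disjoint affine copies of $\overline{\mathbb D}_{Z^2}$ along $(-1,1)$. The folds and the lateral branch of $y^\star(\tau)$ are holomorphic near $N+1$ disjoint closed topological discs. Let $\mathcal D$ be the union of the real traces of these discs at $\tau_r$. The resulting map has the following properties.

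* It has exactly $N$ critical points $c_1,\dots,c_N$ in $\mathcal D$, all quadratic.
* It sends $\partial\mathcal D$ outside $\mathcal D$.
* It has negative Schwarzian derivative on $\mathcal D$.

For the last property, every real fold satisfies
$$Sq_k=-\frac3{2x^2}+O\Big(\frac{\eta x^2}{R^2}\Big)<0,$$
and the lateral branch is a composition of folds of the preceding state. All three properties persist under small holomorphic perturbations.

Extend the map smoothly to a map of $[-1,1]$ into its interior with non-degenerate critical points. This can be done uniformly for small $r$ and for $\tau$ near $\tau_r$. Replace the dependence on $\tau$ by its affine part, which causes an error $O(r^2)$.

Next approximate both coefficients by real polynomials, in $C^2$ on the interval and uniformly near the discs. This is possible by applying Mergelyan's theorem to the second derivatives and integrating twice. Rescaling $\tau-\tau_r$ gives a family $P+tQ$. Let $\mathcal U$ be a small neighbourhood of it in $\mathcal F$.

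The maps $f_t$ of a family in $\mathcal U$ need not be even near $c_k$. Let $\sigma_k$ be the local involution with $f_t\circ\sigma_k=f_t$, and use the chart $(x-\sigma_k(x))/2$. In this chart $f_t$ is even. The chart depends holomorphically on $f_t$ and is close to the identity on the unit disc of copy $k$.

The branches which define $\mathcal R_i$ persist for $f_t$, and all the domains of the renormalized state lie within these charts. They therefore define a state depending holomorphically on $f_t$. For close enough approximations and small enough $\mathcal U$, the resulting curve of states satisfies Proposition 4.3.

Thus every family in $\mathcal U$ satisfies part 1 of Theorem A, and contains a map $f$ admitting the infinite sequence of renormalizations described above.

## 5. Wild attractors for the selected maps

Fix such a map $f$, and put
$$\mathcal K=\{x:f^l(x)\in\mathcal D\text{ for all }l\ge0\}.$$
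This is a compact subset of the interior of $\mathcal D$. We show that it has positive measure and empty interior.

From now on $n$ numbers individual renormalizations rather than blocks. Let $x_n$ be the coordinate of level $n$ near $c_1$, so that $x_n=\gamma x_{n+1}$. Let $g_n$ be the corresponding composition of folds.

The folds and the lateral branch of each level are compositions of those of any earlier level. Their domains shrink and their return times tend to infinity. Hence each $c_k$ lies in $\mathcal K$, and its orbit accumulates at $c_1$.

### 5.1. Gaps in the postcritical set

Suppose the steps from levels $n$ and $n+1$ are both $\mathcal R_0$. Let $p_n$ be the fixed point $p$ of level $n$, and put
$$I_n=\{|x_n|\le p_n\},\qquad H_n=\{x\in I_n:g_n(x)<-p_n\}.$$
The set $H_n$ is the *hole* through which points leave $I_n$.

The definition of $g_{n+1}$ extends it until its values reach $|x_n|=Z^2/2$. Let $W_n$ be the central interval on which this extension takes values in $I_n$. To compare these intervals we use
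$$\zeta(x)=\frac{\ell\log|x_{n+1}|}{\log Z}.$$

**Lemma 5.1.** *The sets $I_{n+1}\subset W_n\subset H_n$ are central intervals whose endpoints have $\zeta=o(1)$, $3+o(1)$ and $6+o(1)$ respectively. The map $g_n$ sends each component of $I_n\setminus H_n$ diffeomorphically onto $I_n$. In the coordinate of level $n+1$,*
$$g_{n+1}(x)=x^\ell(1+o(1))\qquad\text{for }1/2\le\zeta\le9/2. \tag{5.1}$$

*Proof.* At level $n+1$ the parameters $a_k$, $k<N$, are $O(Z^{-5})$. They are therefore negligible for $|x_{n+1}|\ge1$.

On $|x_n|\le2Z^{3/2}$ the branch $U_N$ has distortion $1+o(1)$, by (3.4) and the bound on $\psi_0$. This gives (5.1). Since $|\gamma|=Z^{-3}(1+o(1))$, it also locates $W_n$.

By (3.4),
$$\frac{G^j(z)-p}{(G^j)'(z)}\asymp\frac{G(z)-p}{G'(z)}=Z^{1+o(1)}.$$
Also $\gamma^\ell=\gamma U_N'(0)\asymp|\gamma|\,(G^j)'(z)/b$, with $b=Z^{2+o(1)}$. Hence the critical value of $g_n$ lies beyond $-p_n$ at distance $Z^{6+o(1)}\gamma^\ell$. This locates $H_n$. All critical points of $g_n$ in $I_n$ lie in $|x_{n+1}|<1$, which gives the remaining assertion. $\square$

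In particular,
$$\frac{|I_{n+1}|}{|H_n|}=1-O\Big(\frac{\log Z}{\ell}\Big),\qquad \frac{|H_n|}{|I_n|}=O(Z^{-3}). \tag{5.2}$$
These two estimates produce the drift. The hole is so small that orbits enter it almost uniformly, and almost all of it belongs to the next level.

More precisely, every branch of the first entry map of $g_n$ from $I_n$ to $H_n$ extends diffeomorphically over $I_n$. By the Koebe principle [MS, Ch. IV], its distortion is $1+O(Z^{-3})$. Almost every point of $I_n$ enters $H_n$. Indeed, the critical values of $g_n$ lie outside $I_n$, so by the same principle a definite proportion of each surviving interval enters at the next step.

Call $n$ *good* if the steps from levels $n-1$, $n$ and $n+1$ are all $\mathcal R_0$. The good levels form runs of length $m-2$. For good $n$ put
$$S_n=H_n\setminus W_n,\qquad \widehat S_n=\{2<\zeta<7\}.$$
Each component of $\widehat S_n$ contains a neighbourhood of definite relative size of a component of $S_n$.

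**Lemma 5.2.**

1. *The orbits of $c_1,\dots,c_N$ avoid every $\widehat S_n$. The orbits of the endpoints of the sets $S_l$ avoid every $S_n$.*
2. *For good $n$, an orbit starting in $I_n$ stays in $\mathcal D$ and avoids every $S_l$, $l<n$, as long as it has not visited $S_n$.*

*Proof.* An orbit segment representing a fold or the lateral branch of level $n$ avoids $\{|x_n|\le1/4\}$ at intermediate times. This follows by induction. In each of our renormalizations, the intermediate points in copy $1$ have modulus greater than $1/2$, and $|\gamma|<1$.

For good $n$, the set $\widehat S_n$ lies in $\{|x_n|\le1/4\}$. It is disjoint from the domain of the unextended map $g_{n+1}$, where $\zeta\le1+o(1)$. It is also disjoint from the lateral domain of level $n+1$, where $|x_{n+1}|\asymp Z$. We conclude:

$(*)$ *An orbit segment composed of maps of levels greater than $n$ meets $\widehat S_n$ at most at its last point.*

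This proves the assertion about the critical orbits.

The endpoints of $S_l$ are sent to $\pm p_l$ by $g_l$ or by the extended $g_{l+1}$. Both are compositions of maps of level $l$, and $p_l$ is fixed by $g_l$. These orbits avoid $S_n$ for $n<l$ by $(*)$, and for $n\ge l$ by the first paragraph.

For part 2, apply $g_n$ on $I_n\setminus H_n$ and the extended $g_{n+1}$ on $W_n$. Both take values in $I_n$, so we can continue until the orbit is in $S_n$. Now use $(*)$. $\square$

### 5.2. The random walk

Consider the successive visits of an orbit to $\bigcup S_n$, as long as it stays in $\mathcal D$. By Lemma 5.2(1), a finite history of visits, including their times and the branches used, defines an interval. The corresponding iterate maps this interval onto a component of some $S_n$, and extends diffeomorphically over the component of $\widehat S_n$.

These extensions stay in $\mathcal D$, because $f(\partial\mathcal D)\cap\mathcal D=\varnothing$. By the Koebe principle, the conditional distribution of Lebesgue measure given any history is uniform on that component up to an absolute factor.

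**Lemma 5.3.** *Put $k=\lfloor\sqrt\ell\rfloor$. There are an absolute constant $c\in(0,1)$ and a constant $c_N>0$ with the following property. Condition on any history ending in $S_n$, where $n$ is not the first good level. Regard the absence of a further visit as a visit to level $\infty$.*

1. *The next visit is at a level no lower than the good level preceding $n$.*
2. *If $n+k$ lies in the same run as $n$, the next visit has level at least $n+k$ with probability at least $c$.*
3. *Otherwise, it has level at least the first level $n'$ of the next run with probability at least $c_N$.*

*Proof.* Part 1 is Lemma 5.2(2), applied to the preceding good level.

The part $7/2\le\zeta\le9/2$ occupies a proportion $1/3+o(1)$ of each component of $S_n$. By (5.1), the map $g_{n+1}$ sends it into $I_{n-1}\setminus H_{n-1}$.

Up to a null set, the image is covered by first entry domains to $H_{n-1}$. By the Koebe principle, each such domain is short compared with its distance from $c_1$. Hence $g_{n+1}$ has small distortion on its preimage. It follows that at least a quarter of each component of $S_n$ consists of intervals mapped onto $H_{n-1}$ with distortion $1+o(1)$. By the proof of Lemma 5.2, no set $S_l$ is visited on the way.

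For part 3, note that $I_{n'}\subset H_{n-1}$ has relative length bounded below in terms of $N$. Indeed, there are at most $k+10$ intervening steps, each with $|\gamma|\ge Z^{-4}$. Now apply Lemma 5.2(2) at level $n'$.

For part 2, let $n-1\le l<n+k$. Call a point of $H_l$ *successful* if it lies in $I_{l+1}$ and, when $l<n+k-1$, its first entry to $H_{l+1}$ is successful. By (5.2), the proportions $e_l$ of unsuccessful points satisfy
$$e_l\le O(\log Z/\ell)+(1+O(Z^{-3}))\,e_{l+1},\qquad e_{n+k}=0.$$
Hence $e_{n-1}=O(k\log Z/\ell)=o(1)$. A successful point reaches $I_{n+k}$ before visiting any $S_l$ with $l<n+k$. Apply Lemma 5.2(2) at level $n+k$. $\square$

**Proposition 5.4.** *If $m$ is large in terms of $N$, then $\mathcal K$ has positive Lebesgue measure.*

*Proof.* Renumber the good levels as $0,1,2,\dots$, and put $\theta=1-c/4$. Define $\Delta_0=1$. Within a run, let $\Delta_n=\theta\Delta_{n-1}$. At the first level of a new run, let $\Delta_n=c_N^{-1}\theta^{-k}\Delta_{n-1}$. For large $m$ the series $\sum\Delta_n$ converges. Put
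$$V(n)=\sum_{l>n}\Delta_l,\qquad V(\infty)=0.$$

By Lemma 5.3(1), one step from level $n\geq1$ increases $V$ by at most $\Delta_n$. In case 2 of that lemma, the expected decrease is at least
$$c\,(\theta+\dots+\theta^k)\,\Delta_n\ge\Delta_n,$$
since $k$ is large. In case 3 it is at least $c_N\Delta_{n'}\ge\Delta_n$.

So $V$, evaluated along the visits and stopped at level $0$, is a non-negative supermartingale. A point of $S_1$ therefore visits $S_0$ with probability at most $V(1)/V(0)<1$. By Lemma 5.2(2), the remaining points belong to $\mathcal K$. $\square$

### 5.3. Existence of the wild attractor

**Lemma 5.5.** *The set $\mathcal K$ has empty interior.*

*Proof.* Suppose not. Since $f$ has no wandering intervals [MS, Ch. IV], the set $\mathcal K$ has a periodic non-degenerate component $J$.

The cycle of $J$ contains a critical point. Otherwise, some iterate is a diffeomorphism of $J$ with negative Schwarzian derivative which fixes both endpoints. Its derivative at the endpoints is at least $1$, because they are limits of points outside $\mathcal K$. By the minimum principle the derivative exceeds $1$ inside $J$, which is impossible.

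Every critical orbit in $\mathcal D$ accumulates at $c_1$, so the cycle contains $c_1$. As $\mathcal K$ is invariant under the local involution at $c_1$, it contains a neighbourhood of $c_1$. In particular it contains $\Omega_n=\{|x_n|\le Z^2/2\}$ for some level $n$.

We claim that $\Omega_{n+1}\subset\mathcal K$ implies $\Omega_n\subset\mathcal K$. For a saddle-node step, $\Omega_{n+1}$ contains the lateral domain of level $n$, which is mapped onto $\Omega_n$.

For a step $\mathcal R_i$, the interval $\Omega_{n+1}$ contains both $c_1$ and the new lateral domain. By construction, a common iterate sends these to opposite sides of $-p$. Further iterates of $g_n$ then cover $(p,R/2)$. This interval contains the lateral domain of level $n$, and the claim follows.

The same argument applies to the initial renormalization of §4.4. It shows that $\mathcal K$ contains the whole lateral component of $\mathcal D$, whose endpoints escape. This is a contradiction. $\square$

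*Proof of Theorem A.* It remains to show that the map $f$ selected in §4.4 has a wild Cantor attractor.

By a theorem of van Strien and Vargas [SV], for a smooth interval map with non-flat critical points and almost every $x$, the set $\omega(x)$ is one of the following: a periodic attractor (possibly one-sided), a cycle of intervals, or a minimal Cantor set $\omega(c)$ with $c$ a critical point.

For $x\in\mathcal K$ we have $\omega(x)\subset\mathcal K\subset\operatorname{int}\mathcal D$. Either of the first two possibilities would give an interval in $\mathcal K$, contrary to Lemma 5.5. There are finitely many critical points. So by Proposition 5.4, some minimal Cantor set $\mathcal C\subset\mathcal K$ has a basin of positive measure.

Every orbit converging to $\mathcal C$ eventually stays in $\mathcal D$. Hence
$$B(\mathcal C)\subset\bigcup_{l\ge0}f^{-l}(\mathcal K),$$
and this set is meagre by Lemma 5.5. $\square$

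## 6. Open problems

Analyticity enters through the Cauchy estimates in Sections 3 and 4.

**Problem 6.1.** Does Theorem A hold for families of $C^r$ maps, for some finite $r$ or for $r=\infty$?

The number $N$ in our construction is large, while one quadratic critical point is not enough.

**Problem 6.2.** What is the least number of quadratic critical points for which wild attractors occur robustly in one-parameter families?
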